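\documentclass[final,leqno]{siamltex}
\usepackage{amsmath,amssymb}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\md}{\partial^\bullet}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{An unfitted method of arbitrary order for coupled surface evolution through changes of topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a closed surface in $\R^3$ that moves by mean curvature plus a forcing $g(u)$, where $u$ solves a reaction--diffusion equation on the surface itself. Both unknowns are computed by an explicit narrow band scheme on a fixed uniform bulk grid. If the singularities are spherical or cylindrical, we prove that the error has an asymptotic expansion to all orders which persists through every change of topology. Extrapolation therefore gives any prescribed order of convergence away from the singular points, including at later times, with neither refinement nor surgery. Solutions with such singularities are consequently unique. We also prove that they exist globally if $g$ is small in the maximum norm and the initial surface is mean convex, or is a topological sphere, or belongs to an open and dense set of embedded surfaces.
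\end{abstract}

\begin{keywords}
Unfitted methods; narrow band; surface equations; forced mean curvature flow; topological change; error analysis
\end{keywords}

\section{Introduction}

\subsection{Model equations and motivation}

This article concerns the approximation of the following problem on a bulk grid that is independent of the geometry.

\noindent\emph{Model parabolic equation on an unknown surface}:
Let $\Gamma_0\subset\R^3$ be a smooth closed embedded surface and $u^0\in C^\infty(\Gamma_0)$. Let $f,g$ be smooth functions of $(x,t,u)$, bounded together with each of their derivatives. Find surfaces $\Gamma(t)$ and a real function $u$ on them with
\begin{equation}\label{model}
 V=-H+g(x,t,u),\qquad \md u-\Delta_\Gamma u=f(x,t,u),
\end{equation}
and $\Gamma(0)=\Gamma_0$, $u(\cdot,0)=u^0$. Here $\nu$ is the outer normal, $V$ the normal velocity, $H=\nabla_\Gamma\cdot\nu$, and $\md$ the time derivative along normal trajectories.

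Necks of $\Gamma(t)$ may pinch off and components may vanish. A principal attraction of unfitted methods is that they continue through such events without intervention. However, a fixed grid cannot resolve a collapsing neck. One wants to know whether the computation still approximates a well defined solution afterwards, and how much accuracy has been lost. Earlier work treats the difficulties separately.

\noindent\emph{Unfitted methods on given smooth surfaces}:
Deckelnick, Elliott and Ranner \cite{DER}, following \cite{ORG}, analyse sharp interface and narrow band methods and propose a scheme for evolving surfaces. Their motivation, problems in which the surface is itself unknown, is our starting point. Error bounds on prescribed evolving surfaces are proved in \cite{OR14,LOX}.

\noindent\emph{Unknown smooth surfaces}:
For curvature flow coupled to diffusion, convergence of parametric methods is known while the solution is smooth \cite{BDS,KLL}. See \cite{BL} for an unfitted method for boundary motion driven by a bulk equation.

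\noindent\emph{Prescribed changes of topology}:
Olshanskii and Reusken \cite{OR25,OR26} treat the heat equation in given domains with certain topological transitions. Their error bound assumes a sufficiently smooth solution.

\noindent\emph{Curvature flow alone}:
Monotone schemes converge to the level set flow \cite{ES} past singularities \cite{BS,CDM}, and a fractional rate is proved in \cite{Dec}. These arguments use the comparison principle, which \eqref{model} lacks. A parametric algorithm with surgery is given in \cite{Kov}. For $g=0$ the flow is unique through spherical and cylindrical singularities \cite{CHH}, and generically there are no others \cite{CCMS,BK23}.

We know of no earlier uniqueness or convergence theorem for \eqref{model} beyond a neck singularity.

\subsection{The new method}

Let $\varphi(z)=c\exp(-1/(1-|z|^2))$ for $|z|<1$ and $\varphi=0$ elsewhere, with $\int_{\R^3}\varphi=1$. The time step $\tau$, the stencil radius $\ell$ and the grid size $h$ are related by
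\begin{equation}\label{steps}
 \tau=\tfrac12\ell^2\int z_1^2\varphi(z)\dd z,\qquad h\le\tau^{1/2+\theta},
\end{equation}
where $\theta>0$ is fixed. Thus $\tau=h$ is allowed, and so is $\tau=h^{2-\delta}$ for small $\delta>0$. We put $t_m=m\tau$ and associate with nodal values $v$ the smooth function
\[
 Q_hv(x)=\sum_{y\in h\mathbb Z^3}\varphi\Big(\frac{x-y}\ell\Big)v(y)\Big/\sum_{y\in h\mathbb Z^3}\varphi\Big(\frac{x-y}\ell\Big).
\]
Let $K_h^0$ be the compact region bounded by $\Gamma_0$ and $u_h^0=u^0$. Given $K_h^m$ and $u_h^m$, let $d_h^m$ be the signed distance to $\Gamma_h^m=\partial K_h^m$, negative inside. Let $p_h^m(y)$ be any point of $\Gamma_h^m$ closest to $y$, and $u_h^{m,e}=u_h^m\circ p_h^m$. The scheme is
\begin{equation}\label{scheme}
\begin{aligned}
 \Phi_h^{m+1}&=Q_h\big(d_h^m-\tau g(\cdot,t_m,u_h^{m,e})\big),\qquad K_h^{m+1}=\{\Phi_h^{m+1}\le0\},\\
 u_h^{m+1}&=Q_h\big(u_h^{m,e}+\tau f(\cdot,t_m,u_h^{m,e})\big).
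\end{aligned}
\end{equation}
If $K_h^m$ is empty, it stays empty. Only nodes within $O(\ell)$ of $\Gamma_h^m$ influence the new surface and the values on it. The scheme combines the signed distance algorithm of \cite{ERT} with the closest point idea of \cite{RM}.

For order $k$, run \eqref{scheme} on the same grid with the steps $\tau/i$, $i=1,\dots,k$. At time $t_m$ combine the results $d_h$ and $u_h^e$ with the weights $\omega_i$ determined by $\sum_i\omega_ii^{-j}=\delta_{j0}$, $0\le j<k$. Call the combinations $d_{h,k}^m$ and $u_{h,k}^m$.

Let $d$ be the exact signed distance, $u^e$ the closest point extension of $u$, and $r$ the local curvature scale defined in \eqref{defr}. For solutions with spherical and cylindrical singularities, Theorem~\ref{main} gives
\begin{equation}\label{bound}
 r^{-1}|d_{h,k}^m-d|+|u_{h,k}^m-u^e|\le C\tau^kr^{-2k-\eps}
 \quad\mbox{where } |d|\le\sqrt\tau,\ r\ge\tau^{1/2-\eps}.
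\end{equation}
Hence the error is $O(\tau^k)$ on every compact set of regular points, however many singularities lie in its past. Theorem~\ref{exist} shows that the hypothesis on the solution holds for generic $\Gamma_0$ and small $g$.

The reason for \eqref{bound} is that errors committed at a small curvature scale are forgotten faster than any power of that scale. We prove this with large powers of the curvature as weights and Liouville theorems on the singularity models. This strategy is due to Bamler and Kleiner \cite{BK22}, who used it for Ricci flow. The list of models is due to Choi, Haslhofer and Hershkovits \cite{CHH}, and comparison with a corrected solution of high order goes back to Strang \cite{Str}.

The equation for $u$ has no dilution term $u\,VH$, and this matters; see Remark~\ref{dilution}. We also use that $H$ and $\Delta_\Gamma u$ have the same coefficient. Closest points are taken to be exact, and no computations are reported.

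\subsection{Outline}

In \S\ref{prelim} we define the class of solutions. The Liouville theorems and the linear theory are in \S\ref{linear}. The error analysis and uniqueness occupy \S\ref{band}, and existence is proved in \S\ref{existence}.

\section{Preliminaries}\label{prelim}

\subsection{Singularity models and admissible solutions}

For $X=(x,t)$ and $Y=(y,t')$ let $|X-Y|=\max\{|x-y|,|t-t'|^{1/2}\}$. The symbol $\dist$ refers to this metric. Rescaling by $s$ about $X$ is the map $Y\mapsto((y-x)/s,(t'-t)/s^2)$. A point of the space--time track of an evolving surface is \emph{regular} if nearby the track is a smooth family of surfaces, and \emph{singular} otherwise. Tracks \emph{converge} if they converge locally in Hausdorff distance, and smoothly with one sheet near each regular point of the limit. The second fundamental form is denoted by $A$.

A \emph{model} is the track, of any position and size, of one of four ancient solutions of $V=-H$: the shrinking sphere, the shrinking cylinder, the translating bowl or the ancient oval. We use the following properties \cite{ADS,CHH}. A model is a graph $\{t=t_*(x)\}$ over $\R^3$. Before the extinction time $\sup t_*\le\infty$ its slices are smooth, connected and convex, with $H=1/|\nabla t_*|>0$. At a finite extinction time the curvature blows up at every remaining point. Except for the bowl, $\sup|A(\cdot,t)|\to0$ as $t\to-\infty$. For the normalized bowl $t_*=x_3-\phi(x')$, where $x'=(x_1,x_2)$, and $|A|\to0$ as $|x'|\to\infty$.

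\begin{theorem}[{\cite[Corollary 1.4]{CHH}}]\label{chh}
There is $\Upsilon\in(\sqrt{2\pi/e},2)$ such that every nonempty ancient, unit-regular, cyclic, integral Brakke flow in $\R^3$ with entropy less than $\Upsilon$ is a static plane or a model.
\end{theorem}

By the compactness and regularity theorems for such flows \cite{Ilm,Wh05,Wh09}, the planes and models meeting a fixed compact set form a compact family.

\begin{definition}\label{adm}
An admissible solution consists of a closed set $\M\subset\R^3\times[0,\infty)$ with slices $\Gamma(t)$ and regular part $\Reg$, a partition of its complement into relatively open sets $\Omega^-$ and $\Omega^+$, and a function $u\in C^\infty(\Reg)$. We require $\M$, $\Omega^-$ and $u$ to be bounded on bounded time intervals, and:

{\rm(i)} $\Gamma(0)=\Gamma_0$ consists of regular points and $u(\cdot,0)=u^0$. The sets $\Omega^\pm$ lie on opposite sides of $\Reg$, and \eqref{model} holds on $\Reg$ with $\nu$ pointing into $\Omega^+$.

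{\rm(ii)} If $X_j\in\M$ tend to a singular point and $s_j\to0$, then a subsequence of the rescalings of $\M$ by $s_j$ about $X_j$ converges to a static plane or a model.
\end{definition}

No finiteness or nondegeneracy of the singularities is assumed. By (ii), $\Reg$ is dense in $\M$, so $\M=\partial\Omega^\pm$. When the limit in (ii) is a model, one of its two complementary components is the limit of $\Omega^+$ and the other is the limit of $\Omega^-$.

Until the end of \S\ref{band} we fix an admissible solution and consider times $t\le T$. Constants may depend on the solution and on $T$.

\subsection{Surface calculus near singularities}

With $|A|^{-1}=0$ at singular points, put
\begin{equation}\label{defr}
 r(X)=\min\Big\{1,\ \inf_{Y\in\M}\max\big(|X-Y|,|A(Y)|^{-1}\big)\Big\}.
\end{equation}
For planes and models we omit the cutoff at $1$. The function $r$ is $1$-Lipschitz and vanishes exactly on the singular set, and $\dist(X,\M)\le r(X)$ if $r(X)<1$. In (ii), and along convergent sequences of models, the rescaled functions $r$ converge to that of the limit. Indeed $|A|$ converges at regular points, and singular points of a model are limits of regular points with $|A|\to\infty$.

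Let $d(\cdot,t)$ be the signed distance to $\Gamma(t)$, positive in $\Omega^+$.

\begin{lemma}\label{geom}
There is $c_0>0$ such that on $\N=\{\dist(\cdot,\M)<c_0r\}$ the function $d$ is smooth and
\[
 |\partial_t^i\nabla^jd|\le C_{ij}r^{1-j-2i},\qquad |d|\le C\dist(\cdot,\M).
\]
The same holds uniformly for models, on which moreover $Hr\ge c>0$.
\end{lemma}

\begin{proof}
Rescale by $r(X)$ about $X\in\Reg$. Every sequence of such rescalings has a subsequence converging smoothly, with one sheet, in the open unit ball. This is clear if $r(X)$ stays away from zero. Otherwise it follows from (ii), as the limit has $r(0)=1$. Hence the rescaled tracks are single graphs in a ball of fixed size, with uniform bounds on all derivatives. For models use their compactness, and note that a limit with $r(0)=1$ is not a plane and so has $H(0)>0$.
\end{proof}

Functions on $\Reg$ are extended to $\N$ constantly along normals. For a positive weight $\omega$ we write $z\prec\omega$ if $|\partial_t^i\nabla^jz|\le C_{ij}\,\omega\,r^{-j-2i}$ for all $i,j$. We write $z\in S^s$ if $z\prec r^{s-\eps}$ for all $\eps>0$. Local parabolic estimates give $u\prec1$.

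\subsection{Weak set flows}

A \emph{strong barrier} is a smooth family of compact regions, on a compact time interval, whose boundaries satisfy $V+H<0$. A closed set $Z\subset\R^3\times\R$ is a \emph{weak set flow} if every strong barrier that is initially disjoint from $Z$ remains so. This agrees with the usual definitions \cite[\S7]{HW}. Write $\Delta_1\psi=|\nabla\psi|\,\nabla\cdot(\nabla\psi/|\nabla\psi|)$. We need three facts, the first two from \cite[\S\S3--4]{HW} and the third from \cite{Wh24}.

(W1) Every point of $Z$ is a limit of points of $Z$ at earlier times.

(W2) If $\psi$ is smooth and its restriction to $Z\cap\{t\le t_0\}$ has a local maximum at $(x_0,t_0)$ with $\nabla\psi\ne0$, then $\psi_t\ge\Delta_1\psi$ there.

(W3) Two weak set flows whose slices have positive distance at some time are disjoint at all later times.

\section{Estimates on the singular surface}\label{linear}

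For $\kappa\in\{0,1\}$ let
\[
 L_\kappa=\md-\Delta_\Gamma-\kappa|A|^2 .
\]
On a model $L_\kappa(H^\kappa)=0$. Subsolutions are upper semicontinuous and understood in the viscosity sense. They are stable under upper relaxed limits when the surfaces converge smoothly.

\subsection{Two Liouville theorems}

\begin{lemma}\label{liou1}
Let $\beta>\kappa$. If $L_\kappa w\le0$ and $0\le w\le r^{-\beta}$ on the regular part of a model, then $w=0$.
\end{lemma}

\begin{proof}
Fix $t_0$ before extinction and redefine $w=0$ for $t>t_0$. This is still a subsolution. Since $r\ge c$ for $t\le t_0$ and $w/H^\kappa\le Cr^{\kappa-\beta}$, the number $s=\sup w/H^\kappa$ is finite.

Suppose $s>0$. Along a maximizing sequence we have $c\le r\le C$. Translate its points to the origin and pass to a limit. We obtain a model that is regular at the origin, and on it a subsolution $w'\le\min\{sH^\kappa,r^{-\beta}\}$ with $w'=sH^\kappa$ at the origin. The strong maximum principle \cite{DaL} gives $w'=sH^\kappa$ for all $t\le0$. Thus $sH^\kappa\le r^{-\beta}\le CH^\beta$, so $H$ has a positive lower bound on $\{t\le0\}$. No model has this property.
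\end{proof}

\begin{remark}\label{dilution}\rm
On the bowl, $e^{t-x_3}$ solves $\md w+wVH-\Delta_\Gamma w=0$ and decays faster than every power of $r$. Thus the lemma fails for a conserved density, because a retracting tip retains the mass it has collected.
\end{remark}

\begin{lemma}\label{liou2}
Let $\M'$ be a model, $\Omega$ one of the two components of its complement, $Z$ a weak set flow, and $\beta>1$. Suppose that $\dist(X,\M')\le Cr(X)^{-\beta}$ for all $X\in Z\cap\Omega$ with $t<0$. Then $Z\cap\Omega\cap\{t\le0\}$ is empty.
\end{lemma}

\begin{proof}
Let $\vartheta=\pm(t-t_*)$, with the sign that makes $\Omega=\{\vartheta>0\}$. It solves $\vartheta_t=\Delta_1\vartheta$, and its superlevel sets are weak set flows. Since $|\nabla t_*|=1/H\le Cr$, Lemma~\ref{geom} gives $\vartheta\le Cr^{1-\beta}$ at those points of $Z\cap\Omega\cap\{t<0\}$ where $r$ is large.

If $\M'$ is not a bowl, then $r\to\infty$ uniformly as $t\to-\infty$. Given $\eps>0$, we therefore have $\vartheta\le\eps$ on $Z$ at all early times. At such a time the slices of $\{\vartheta\le\eps\}$ and $\{\vartheta\ge2\eps\}$ have positive distance. By (W3), $\vartheta<2\eps$ on all of $Z$, and we let $\eps\to0$.

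Now let $\M'$ be the normalized bowl. The supremum $s$ of $\vartheta$ on $Z\cap\{t<0\}$ is finite, because $\vartheta$ is bounded on each set $\{r\le C\}$. Suppose $s>0$. Choose $R$ such that $\vartheta\le s/2$ on $Z\cap\{t<0,\ |x'|\ge R\}$.

The linearization of $\Delta_1$ at $\vartheta$ is elliptic on functions of $x'$. It has no term of order zero, and its coefficients depend only on $x'$. Choosing successively $\Lambda$ large, $\delta$ small and $\delta'$ small, we find that
\[
 \psi=\vartheta+\delta e^{\Lambda x_1}+\delta't
\]
satisfies $\psi_t<\Delta_1\psi$ for $|x'|\le R$, and that $\delta e^{\Lambda R}\le s/8$.

Take a point of $Z$ at a time $t_1<0$ with $\vartheta>7s/8$, and put $t_0=t_1-s/(4\delta')$. The maximum of $\psi$ on the compact set
\[
 Z\cap\{|x'|\le R,\ \vartheta\ge0,\ t_0\le t\le t_1\}
\]
exceeds $7s/8+\delta't_1$. It is therefore not attained where $|x'|=R$, $\vartheta=0$ or $t=t_0$. This contradicts (W2). Hence $s\le0$, and (W1) covers the time $t=0$.
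\end{proof}

\subsection{Linear equations}

We return to the admissible solution.

\begin{lemma}\label{weighted}
Let $\beta>\kappa$ and $M\ge0$.

{\rm(a)} If $L_\kappa z\le Mr^{-\beta-2}$ on $\Reg$, $z\le0$ at $t=0$ and $\sup r^\beta z<\infty$, then $z\le CMr^{-\beta}$.

{\rm(b)} For smooth initial values and smooth $F=O(r^{-\beta-2})$, the equation $L_\kappa z=F$ has a unique solution $z=O(r^{-\beta})$ on $\Reg$.

{\rm(c)} There is $W\prec r^{-\beta}$ with $W\ge cr^{-\beta}$ and $L_\kappa W\ge cr^{-2}W$.
\end{lemma}

\begin{proof}
(a) Replace $z$ by its positive part, extended by zero for $t>T$. It suffices to find $\lambda$, independent of $z$ and $M$, with $\sup e^{-\lambda t}r^\beta z\le\lambda M$. If this fails for each $\lambda=j\in\mathbb N$, normalization gives $w_j\ge0$, vanishing at $t=0$, with
\[
 \sup r^\beta w_j=1,\qquad L_\kappa w_j+jw_j\le j^{-1}r^{-\beta-2}.
\]
Choose $X_j$ with $r_j^\beta w_j(X_j)\ge1/2$, where $r_j=r(X_j)$. Let $\zeta\ge0$ vanish at $X_j$, equal $2^\beta$ at distance $r_j/2$ from $X_j$, and have derivatives bounded on the scale $r_j$. In that ball $r_j^\beta w_j-\zeta$ has an interior maximum, at a positive time and of value at least $1/2$. Testing there gives $j\le Cr_j^{-2}$, so $r_j\to0$.

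The rescalings by $r_j$ about $X_j$ now subconverge to a model. The upper relaxed limit of $r_j^\beta w_j$ satisfies the hypotheses of Lemma~\ref{liou1} and is at least $1/2$ at the origin, a contradiction.

(b) Uniqueness follows from (a). After subtracting a cutoff of the classical short time solution, we may assume that the initial values vanish and that $F=0$ for small $t$. Treating $F^+$ and $F^-$ separately, we may take $F$ nonnegative and locally Lipschitz. Consider all subsolutions of $L_\kappa z=F$ with $z(\cdot,0)\le0$ and $\sup r^\beta z<\infty$. This family contains $0$ and is bounded above by $Cr^{-\beta}$, by (a). It is closed under maxima and under replacement by solutions in small cylinders. Its supremum vanishes for small $t$ and is a solution, by Perron's method \cite[Chapter III]{Lie}.

(c) A Whitney partition of unity gives a smooth $\tilde r$, comparable to $r$, with $\tilde r\prec r$. Solve $L_\kappa W=\tilde r^{-\beta-2}$ with $W(\cdot,0)=1$. Local estimates give $W\prec r^{-\beta}$. Given $X\in\Reg$, let $\zeta$ be a cutoff on the scale $r(X)$ with $\zeta(X)=1$. For a small constant $c$, part (a) with $M=0$ applies to $cr(X)^{-\beta}\zeta-W$. This proves the lower bound.
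\end{proof}

Given $\beta>1$ and $\lambda\ge1$, let $W_1$ be $e^{\lambda t}$ times the function in (c) for $\kappa=1$ and exponent $\beta$. Let $W_0$ be $e^{\lambda t}$ times that for $\kappa=0$ and exponent $\beta+3/2$. With constants independent of $\lambda$,
\begin{equation}\label{gain}
 W_0\simeq r^{-3/2}W_1,\qquad
 L_\kappa W_\kappa\ge c(r^{-2}+\lambda)W_\kappa\ge c\lambda^{1/4}r^{-3/2}W_\kappa .
\end{equation}
The exponent $3/2$ makes the coupling small in both directions.

\begin{lemma}\label{system}
Let $\xi_1,\xi_2,\xi_3\prec1$, $\xi_4\prec r^{-3}$ and $\xi_5\prec r^{-2}$. If $j\ge1$, $F_1\in S^{-2j-1}$ and $F_0\in S^{-2j-2}$, then
\begin{equation}\label{linsys}
 L_1\eta=\xi_1\eta+\xi_2z+F_1,\qquad
 L_0z=\xi_3z+\xi_4\eta+\xi_5\cdot\nabla_\Gamma\eta+F_0
\end{equation}
has a solution $\eta\in S^{1-2j}$, $z\in S^{-2j}$ with zero initial values.
\end{lemma}

\begin{proof}
Fix $\beta>2j-1$ and use the norm $\sup|\eta|/W_1+\sup|z|/W_0$. Given a smooth pair of norm at most $1$, solve with zero initial values
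\[
 L_1\bar\eta=\xi_1\eta+\xi_2z,\qquad L_0\bar z=\xi_3z+\xi_4\bar\eta+\xi_5\cdot\nabla_\Gamma\bar\eta .
\]
Then $|L_1\bar\eta|\le Cr^{-3/2}W_1$. By \eqref{gain} and Lemma~\ref{weighted}(a), $|\bar\eta|\le C\lambda^{-1/4}W_1$. The gradient estimate on backward cylinders gives $|\nabla_\Gamma\bar\eta|\le CW_1/r$. Hence $|L_0\bar z|\le Cr^{-3/2}W_0$ and $|\bar z|\le C\lambda^{-1/4}W_0$.

For large $\lambda$ a Neumann series therefore yields a unique solution of finite norm. It is smooth by local regularity, and independent of $\beta$ by uniqueness. The right hand side of the second equation is $O(r^{-\beta-3})$, so Lemma~\ref{weighted}(b) improves the bound on $z$ to $O(r^{-\beta-1})$. Local estimates give $\eta\prec r^{-\beta}$ and $z\prec r^{-\beta-1}$.
\end{proof}

\section{Narrow band method}\label{band}

\subsection{Setting up the analysis}

Let $\varphi_\ell=\ell^{-3}\varphi(\cdot/\ell)$. The operator $Q_h$ preserves order and constants, and $\ell^i|\nabla^iQ_hv(x)|\le C_i\sup_{B(x,\ell)}|v|$. In particular, for small $\tau$,
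\begin{equation}\label{crude}
 |\Phi_h^{m+1}-d_h^m|\le2\ell,\qquad |u_h^m|\le\sup|u^0|+T\sup|f| .
\end{equation}
Poisson's summation formula gives, for every integer $q\ge4$,
\begin{equation}\label{quad}
 \ell^i|\nabla^i(Q_hv-\varphi_\ell*v)(x)|\le C_{iq}(h/\ell)^q\max_{j\le q}\sup_{B(x,\ell)}\ell^j|\nabla^jv| .
\end{equation}
By \eqref{steps}, this is smaller than every power of $\ell$ if the derivatives of $v$ are bounded on the scale $\ell$.

The next lemma follows the argument of \cite{BS}. It will control the scheme where the surface is not resolved.

\begin{lemma}\label{limit}
Let $\ell_j\to0$, $s_j\to0$ and $\ell_j/s_j\to0$. Rescale the sets $\bigcup_mK_h^m\times\{t_m\}$ by $s_j$, about points whose times are bounded away from zero. Then every local Hausdorff limit is a weak set flow. The same holds with $\R^3\setminus K_h^m$ in place of $K_h^m$.
\end{lemma}

\begin{proof}
In rescaled variables the stencil radius and the forcing tend to zero. Take a strong barrier initially disjoint from the limit. Enlarge it slightly in space and time to a strong barrier $K(t)$ with the same property, and let $\delta^m$ be the signed distance to $\partial K(t_m)$. Within $3\ell$ of the boundary, Taylor's formula and \eqref{quad} give
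\[
 Q_h\delta^m=\delta^{m+1}+\tau(V+H)+o(\tau).
\]
Further inside, $Q_h\delta^m\le-\ell$. Thus $Q_h\delta^m\le-c\tau$ on $K(t_{m+1})$.

If $K(t_m)\cap K_h^m=\emptyset$, then $d_h^m\ge-\delta^m$, so $\Phi_h^{m+1}>0$ on $K(t_{m+1})$. If $K(t_m)\subset K_h^m$, then $d_h^m\le\delta^m$, so $\Phi_h^{m+1}<0$ there. Both assertions follow by induction on $m$.
\end{proof}

\subsection{Consistency}

Let $E,\bar U$ be functions on $\Reg$, with $E$ small on the scale $r$. Let $\Sigma(t)=\{x+E\nu\}$ and let $D$ be its locally defined signed distance. Let $U$ equal $\bar U(x,t)$ at $x+E\nu$ and be constant along the normals of $\Sigma(t)$. Define
\begin{align*}
 \mathcal E_1&=\varphi_\ell*\big(D-\tau g(\cdot,t,U)\big)(\cdot,t)-D(\cdot,t+\tau),\\
 \mathcal E_0&=\varphi_\ell*\big(U+\tau f(\cdot,t,U)\big)(\cdot,t)-U(\cdot,t+\tau).
\end{align*}

\begin{lemma}\label{consist}
There are $\eta_j\in S^{1-2j}$ and $u_j\in S^{-2j}$, $j\ge1$, vanishing at $t=0$, with the following property. Given $\gamma\in(0,1)$ and $M$, let
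\[
 E=\sum_{j=1}^J\tau^j\eta_j,\qquad \bar U=u+\sum_{j=1}^J\tau^ju_j
\]
with $J$ sufficiently large. Where $r\ge\ell^\gamma$ we then have, for small $\ell$ and within distance $cr$ of $\Sigma$,
\[
 E\prec\tau r^{-1-\eps},\quad D\prec r,\quad U\prec1,\quad \mathcal E_1\prec\tau/r,\quad \mathcal E_0\prec\tau/r^2 .
\]
Moreover, the restrictions of $\mathcal E_1$ and $\mathcal E_0$ to $\Sigma(t+\tau)$ are $\prec\ell^M$.
\end{lemma}

\begin{proof}
First let $E,\bar U$ be arbitrary. Pull the two restrictions back to $\Gamma(t)$, using the graph map and the normal trajectories. They are smooth even functions of $\ell$ that vanish at $\ell=0$. Their Taylor coefficients in $\tau$ are smooth functions of finitely many derivatives of $E$ and $\bar U$. The coefficients of $\tau$ are
\[
 V+H-g\qquad\mbox{and}\qquad-(\md U-\Delta_\Sigma U-f),
\]
evaluated on $\Sigma$. Both vanish at $(E,\bar U)=(0,u)$.

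The linearization of this pair has the form \eqref{linsys}. For the first component, $V+H$ linearizes to $L_1$. For the second, extend $\bar U$ along the normals of $\Gamma$ and write
\[
 \md U-\Delta_\Sigma U=\bar U_t-\Delta\bar U+\nabla^2\bar U(\nu_\Sigma,\nu_\Sigma)+(V+H)\,\nu_\Sigma\cdot\nabla\bar U .
\]
Since $\nu_\Sigma\cdot\nabla\bar U=0$ at $E=0$, the linearization involves only the variation of $E$ and its tangential gradient. The bounds on $\xi_1,\dots,\xi_5$ follow from $u\prec1$.

Now insert the sums. The coefficients of $\tau^{j+1}$ vanish exactly when $(\eta_j,u_j)$ solves \eqref{linsys}, with sources that are polynomials in derivatives of the earlier terms. To estimate these, rescale by the value $r_0$ of $r$ at a given point. The geometry, $u$, and the rescaled data $r_0g$ and $r_0^2f$ have uniformly bounded derivatives. The earlier terms become $r_0^{2i-1}\eta_i$ and $r_0^{2i}u_i$, which are $O(r_0^{-\eps})$ with all derivatives, for every $\eps>0$. The rescaled sources $r_0^{2j+1}F_1$ and $r_0^{2j+2}F_0$ thus have the same property. Lemma~\ref{system} defines $(\eta_j,u_j)$ recursively.

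In the rescaled variables the sums are polynomials in $\sigma^2$ with bounded coefficients, where $\sigma=\ell r_0^{-1-\eps}$, and the stencil radius is at most $\sigma$. For $r_0\ge\ell^\gamma$ and small $\eps$, $\sigma$ is bounded by a positive power of $\ell$. Taylor's theorem bounds the rescaled restrictions and their derivatives by $C\sigma^{2J}$, and it gives the other estimates as well.
\end{proof}

We record a further consequence of this expansion. Let $b>0$ satisfy $b\prec b$, with $b/r$ small, and let $D_\pm$ be the signed distance to the graph of $E\pm b$. Let $x_\pm$ and $x_0$ be the points of the graphs of $E\pm b$ and $E$ over the same point of $\Gamma(t+\tau)$. Differentiating the expansion with respect to the graph function gives
\begin{equation}\label{barrier}
 \varphi_\ell*D_\pm(x_\pm,t)-\varphi_\ell*D(x_0,t)=\pm\tau L_1b+O\big(\tau r^{-2}b\,(b/r+\sigma^2)\big).
\end{equation}

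\subsection{Error analysis}

Fix $\gamma\in[0.9,1)$ and $\beta\ge20$. Take $E,\Sigma,D,U$ from Lemma~\ref{consist} with $M=\beta+10$, and put
\[
 \rho=\ell^\gamma,\qquad b=\rho^{1+\beta}W_1,\qquad a=\rho^{1+\beta}W_0,\qquad
 \rho_1=c_1\rho^{(\beta+1)/(\beta+3/2)} .
\]
The functions $b$ and $a$ will bound the errors in the surface and in $u$. By \eqref{crude} we can fix $c_1$, independently of $\lambda$, so small that
\begin{equation}\label{large}
 a\ge2\big(\sup|u_h^m|+\sup|U|\big)\qquad\mbox{where }r\le3\rho_1 .
\end{equation}
Since $\frac72\gamma(\beta+1)/(\beta+\frac32)>3$ and $br^2\le C_\lambda\rho_1^{7/2}$ for $r\ge\rho_1/2$, we also have
\begin{equation}\label{small}
 b=o(\ell^3/r^2)\qquad\mbox{where }r\ge\rho_1/2 .
\end{equation}
Note that $\rho_1/\rho\to\infty$, and that $\tau a=o(b)$ and $\ell^M=o(\ell^4b)$ for $r\ge\rho$.

Below, $o(1)$ refers to $\ell\to0$ with all other parameters fixed. Constants without a subscript $\lambda$ are independent of $\lambda$ and of the parameters $\alpha,R$ of the next proposition, except in Step~3. Over a distance $O(\ell)$ the functions $r,a,b$ change by a factor $1+o(1)$, so we need not specify where they are evaluated in error terms. A superscript $m$ denotes the time $t_m$.

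On $\Gamma_h^m$, with outer normal $\nu_h$, define
\[
 e^m=D^m,\qquad n^m=\nu_h-\nabla D^m,\qquad w^m=u_h^m-U^m .
\]
The error $n^m$ in the normal drives $w^m$. We absorb it by means of
\[
 Y^m=|w^m|+\chi^m\big((e^m)^2+c_*\tau|n^m|^2\big),\qquad \chi=\alpha a/b^2 .
\]

\begin{proposition}\label{induction}
There are $c_*,\alpha\in(0,1)$ and $\lambda,R\ge1$ such that the following hold for small $\ell$ and all $t_m\le T$.

{\rm(A$_m$)} Let $r(x,t_m)\ge R\rho$. If $d<E-b$ at $(x,t_m)$ then $x\in K_h^m$, and if $d>E+b$ then $x\notin K_h^m$. Outside $\N$ we read $E=b=0$.

{\rm(B$_m$)} Where $r\ge\rho_1$, the set $\Gamma_h^m$ is a normal graph over $\Sigma^m$ whose height has derivatives of order $i$ bounded by $C_ib\ell^{-i}$ for all $i\ge0$, and $Y^m\le a$.
\end{proposition}

\begin{proof}
The parameters are chosen in the order listed. Given $\lambda$, we can make $(|E|+b)/r$ as small as we wish on $\{r\ge R\rho\}$ by taking $R$ large and $\ell$ small. The assertions hold for $m=0$, where all errors vanish. Suppose that they hold at all levels up to $m$.

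\emph{Step 1: first consequences.}
Fix a constant $c_2>0$ that is small compared with $c_0$. Where $r\ge\frac32R\rho$ and $\dist(\cdot,\M)\le2c_2r$, the relevant closest points lie in $\N\cap\{r\ge R\rho\}$. There (A$_m$) gives
\begin{equation}\label{dist}
 D_+^m\le d_h^m\le D_-^m,\qquad |d_h^m-D^m|\le Cb .
\end{equation}
If in addition $|D^m(y)|\le C(\ell+b)$, then
\begin{equation}\label{uerr}
 |u_h^{m,e}(y)-U^m(y)|\le Ca .
\end{equation}
For $r\le2\rho_1$ this follows from \eqref{large}. Otherwise $z=p_h^m(y)$ is within $C\ell$ of $y$, and (B$_m$) gives $|w^m(z)|\le a$ and $|U^m(z)-U^m(y)|\le C\ell|n^m|/r\le Cb/r\le Ca$.

By \eqref{quad}, \eqref{dist}, \eqref{uerr} and $\tau a=o(b)$,
\[
 \ell^i\big|\nabla^i(\Phi_h^{m+1}-D^{m+1}-\mathcal E_1)\big|\le C_ib
 \qquad\mbox{where } r\ge\tfrac34\rho_1,\ |D^m|\le4\ell .
\]
For small $\ell$ these constants do not depend on the constant in \eqref{uerr}, so they do not grow during the induction. In view of \eqref{crude}, \eqref{small} and Lemma~\ref{consist}, the implicit function theorem gives the graph property in (B$_{m+1}$).

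\emph{Step 2: {\rm(A$_{m+1}$)} at $X=(x,t_{m+1})$ with $r(X)\ge2R\rho$.}
If $\dist(X,\M)\ge c_2r$, then by (A$_m$) the ball $B(x,3\ell)$ lies inside $K_h^m$ when $X\in\Omega^-$ and outside when $X\in\Omega^+$. The claim follows from \eqref{crude}.

Otherwise suppose that $d>E+b$ at $X$, that is, $D_+(X)>0$. If $D_+(X)\ge3\ell$, then $\Phi_h^{m+1}(x)>0$ by \eqref{crude} and \eqref{dist}. If not, monotonicity of $Q_h$, \eqref{dist} and \eqref{uerr} give
\[
 \Phi_h^{m+1}(x)\ge\varphi_\ell*\big(D_+^m-\tau g(\cdot,t_m,U^m)\big)(x)-C\tau a .
\]
The convolution increases along the normals of $\Gamma$, so we may replace $x$ by the point $x_+$ on the graph of $E+b$. Moving from $x_+$ to $x_0$ changes the forcing term by at most $C\tau b/r\le C\tau a$. By Lemma~\ref{consist}, \eqref{barrier} and \eqref{gain},
\[
 \Phi_h^{m+1}(x)\ge\tau b\Big(c(r^{-2}+\lambda)-Cr^{-3/2}-\big(C_\lambda b/r+o(1)\big)r^{-2}\Big).
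\]
This is positive if $\lambda$ and then $R$ are large. The case $d<E-b$ is symmetric.

\emph{Step 3: {\rm(A$_{m+1}$)} where $R\rho\le r\le2R\rho$.}
Here all parameters are fixed. Suppose that the induction step fails along a sequence $\ell_j\to0$, at points $X_j=(x_j,t_{m_j+1})$ in this range. Say $x_j\in K_h^{m_j+1}$ although $d>E+b$ at $X_j$. The other case is treated by passing to complements.

In this range $E=o(\rho)$ and $b\ge c\rho$. By Lemma~\ref{geom}, $X_j\in\Omega^+$ and $\dist(X_j,\M)\ge c\rho$. Rescale by $\rho$ about $X_j$. Along a subsequence, $\M$ converges to a limit $\M'$ with $R\le r(0)\le2R$, which is therefore a model. The sets $\Omega^+$ converge to a component $\Omega$ of its complement. By Lemma~\ref{limit}, the discrete regions converge to a weak set flow $Z$. The origin belongs to $Z\cap\Omega$.

Any point of $Z\cap\Omega$ with $t<0$ is a limit of rescaled points $(y,t_i)\in\Omega^+$ with $y\in K_h^i$ and $i\le m_j$. By (A$_i$), such a point satisfies either $r\le R\rho$ or $d\le E+b$. In both cases its distance from $\M$ is at most $C\rho(\rho/r)^\beta+o(\rho)$. So Lemma~\ref{liou2} applies and excludes the origin from $Z\cap\Omega$, a contradiction. This proves (A$_{m+1}$) for all $\ell$ below a threshold independent of $m$.

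\emph{Step 4: recursions for the errors.}
It remains to bound $Y^{m+1}$ at $x\in\Gamma_h^{m+1}$. If $\rho_1\le r\le3\rho_1$, then \eqref{large} and Step~1 give $Y^{m+1}\le a/2+C\alpha a\le a$ for small $\alpha$.

Let $r\ge3\rho_1$. By (B$_m$) and \eqref{small}, near $x$ the surface $\Gamma_h^m$ is a single sheet with curvature at most $C/r$. The derivatives of $d_h^m$ and $u_h^{m,e}$ are bounded on the scale $\ell$. By \eqref{quad} we may replace $Q_h$ by convolution. For a function $v$ on $\Gamma_h^m$ put
\[
 \av v=\int\varphi_\ell(x-y)\,v(p_h^m(y))\dd y,\qquad \mathcal V=\av{(e^m)^2}-\av{e^m}^2 .
\]
Write $y=z+s\nu_h(z)=z+s\nabla D^m(z)+sn^m(z)$, with $z=p_h^m(y)$ and $s=d_h^m(y)=O(\ell)$. Since $n^m\cdot\nabla D^m=-|n^m|^2/2$ and $|n^m|\le Cb/\ell$, Taylor's formula gives
\begin{align}
 D^m(y)&=s+e^m(z)+O(b^2/\ell),\label{tayD}\\
 U^m(y)&=U^m(z)+s\,n^m(z)\cdot\nabla U^m(z)+O(\tau r^{-2}|n^m(z)|).\label{tayU}
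\end{align}
Both $b^2/\ell$ and $\tau a$ are $O(\tau b/r^2)$. By \eqref{tayD} and \eqref{uerr}, near $x$ we have
\[
 \Phi_h^{m+1}=D^{m+1}+\mathcal E_1-\varphi_\ell*(e^m\circ p_h^m)+\zeta,\qquad |\zeta|+\ell|\nabla\zeta|\le C\tau b/r^2 .
\]
The point $x$ is within $Cb$ of $\Sigma^{m+1}$. By Lemma~\ref{consist}, $|\mathcal E_1(x)|\le C\tau b/r^2$ and $\nabla\mathcal E_1(x)=o(1)$. The component of $\nabla\mathcal E_1(x)$ orthogonal to $\nabla D^{m+1}$ is $O(\tau b/r^3)$. Since $\int\nabla\varphi=0$ and $\int|\nabla\varphi|^2/\varphi<\infty$, the Cauchy--Schwarz inequality bounds the gradient of the convolution at $x$ by $C\sqrt{\mathcal V}/\ell$. Evaluating $\Phi_h^{m+1}$ and its gradient at $x$, we find
\[
 |e^{m+1}-\av{e^m}|\le C\tau b/r^2,\qquad \ell|n^{m+1}|\le C\sqrt{\mathcal V}+C\tau b/r^2 .
\]
Hence, for a small constant $c_*$,
\begin{equation}\label{rece}
 (e^{m+1})^2+c_*\tau|n^{m+1}|^2\le\av{(e^m)^2}-\tfrac12\mathcal V+C\tau b^2/r^2 .
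\end{equation}

For $w$ we need a cancellation in the linear term of \eqref{tayU}. In the coordinates $(z,s)$ the volume element is $1+O(|s|/r)$. Since $\varphi$ is radial, $s\mapsto\varphi_\ell(x-y)$ is even about
\[
 s_0=(x-z)\cdot\nu_h(z)=d_h^m(x)+O(\ell^2/r)=O(\tau/r).
\]
The last bound uses \eqref{dist}, \eqref{small} and $D\prec r$. Integrating first in $s$ gives, for any $v$,
\[
 \Big|\int\varphi_\ell(x-y)\,s\,v(z)\dd y\Big|\le C\frac\tau r\av{|v|} .
\]
Apply this with $v=n^m\cdot\nabla U^m$. Together with \eqref{tayU}, \eqref{uerr} and $|\mathcal E_0(x)|\le C\tau b/r^3\le C\tau r^{-3/2}a$, it yields
\begin{equation}\label{recw}
 |w^{m+1}|\le\av{|w^m|}+C\tau r^{-2}\av{|n^m|}+C\tau r^{-3/2}a .
\end{equation}

\emph{Step 5: the bound on $Y^{m+1}$.}
The weights $a$ and $\chi$ are constant along the normals of $\Gamma$, and $|\nu_h-\nu|=o(\ell/r)$. Their values at $z$ and at $y$ therefore differ by a factor $1+o(\tau/r^2)$. Taylor's formula and \eqref{gain} give
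\begin{equation}\label{reca}
 \av{a^m}\le a^{m+1}(x)-c\tau(r^{-2}+\lambda)a .
\end{equation}
In the same way $|\av{\chi^m}-\chi^m(x)|\le C\chi\tau/r^2$ and $|\chi^m(z)-\chi^m(x)|\le C\chi\ell/r$. As $\chi$ contains the factor $e^{-\lambda t}$, we also have $\chi^{m+1}(x)\le(1+C\tau/r^2)\chi^m(x)$.

Since $\av{|(e^m)^2-\av{e^m}^2|}\le Cb\sqrt{\mathcal V}$, it follows that
\[
 \chi^m(x)\av{(e^m)^2}\le\av{\chi^m(e^m)^2}+C\chi\big(\ell b\sqrt{\mathcal V}/r+\tau b^2/r^2\big).
\]
The term with $\sqrt{\mathcal V}$ is absorbed by $-\mathcal V/2$ in \eqref{rece}. Since $\chi b^2=\alpha a$, we obtain
\[
 \chi^{m+1}\big((e^{m+1})^2+c_*\tau|n^{m+1}|^2\big)\le\av{\chi^m(e^m)^2}+C\alpha\tau r^{-2}a .
\]
In \eqref{recw}, Young's inequality and $b\simeq r^{3/2}a$ give
\[
 C\tau r^{-2}|n^m|\le c_*\tau\chi^m|n^m|^2+C\alpha^{-1}\tau r^{-1}a .
\]
Adding these estimates, we arrive at
\[
 Y^{m+1}(x)\le\av{Y^m}+C\tau\big(\alpha r^{-2}+\alpha^{-1}r^{-3/2}\big)a .
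\]
Now $Y^m\le a^m$. Choose $\alpha$ small and then $\lambda$ large. By \eqref{reca}, $Y^{m+1}(x)\le a^{m+1}(x)$, which completes the induction.
\end{proof}

\begin{theorem}\label{main}
Consider an admissible solution of \eqref{model}. There are functions $d_j,v_j$ on $\N$, independent of $h$ and $\tau$, with the following property. Let $T,\eps,\theta>0$ and $k\ge1$. Then for all sufficiently small $\tau$, all $h$ satisfying \eqref{steps}, and all $t_m\le T$:

{\rm(a)} If $\dist((x,t_m),\M)\ge\tau^{1/2-\eps}$, then $x\in K_h^m$ exactly when $(x,t_m)\in\Omega^-$.

{\rm(b)} Where $|d|\le\sqrt\tau$ and $r\ge\tau^{1/2-\eps}$,
\[
 \frac1r\Big|d_h^m-d-\sum_{j=1}^{k-1}\tau^jd_j\Big|+\Big|u_h^{m,e}-u^e-\sum_{j=1}^{k-1}\tau^jv_j\Big|\le C\tau^kr^{-2k-\eps},
\]
and the extrapolated values satisfy \eqref{bound}. The constant is independent of $h$, $\tau$ and $m$.
\end{theorem}

\begin{proof}
Choose $\gamma\in[0.9,1)$ with $\gamma>1-2\eps$. By (A$_m$), every misclassified point is within $C\rho$ of $\M$. This proves (a).

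In the region of (b), $\rho/r$ is bounded by a positive power of $\ell$. For large $\beta$ we therefore have $a+b\le\tau^k$ there. By \eqref{dist} and \eqref{uerr}, we may replace $d_h^m$ and $u_h^{m,e}$ by $D^m$ and $U^m$. Expand these in $\tau$, in the rescaled variables of Lemma~\ref{consist}. The coefficients $d_j,v_j$ depend only on the solution and on $\eta_i,u_i$ for $i\le j$. The remainders are $O(r\sigma^{2k})$ and $O(\sigma^{2k})$, where $\sigma=\ell r^{-1-\eps'}$ and $\eps'>0$ is arbitrarily small. This proves the expansion.

Finally, for small $\tau$ the steps $\tau/i$ satisfy \eqref{steps} with $\theta/2$, and the argument applies on any fixed multiple of the band. The weights $\omega_i$ cancel the sums, which gives \eqref{bound}.
\end{proof}

\begin{corollary}\label{unique}
Admissible solutions are unique. More precisely, suppose that two of them have the same initial data and that their functions $f,g$ agree for $t\le t_0$. Then they agree for $t<t_0$.
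\end{corollary}

\begin{proof}
The discrete solutions coincide up to $t_0$. By (a), $\Omega_1^\pm\cap\Omega_2^\mp$ has no point with $t<t_0$. Since $\M_i=\partial\Omega_i^\pm$, the regions and the tracks agree for these times. The functions agree by (b).
\end{proof}

\section{Existence of admissible solutions}\label{existence}

\subsection{The setting}

Call $\Gamma_0$ \emph{generic} if its level set flow for $V=-H$, taken with multiplicity one, is a Brakke flow $\mu^0$ whose tangent flows are planes, spheres or cylinders of multiplicity one. This holds for all mean convex surfaces \cite{Wh03}. By \cite[\S1.2]{BK23}, which builds on \cite{CCMS,CHH}, it also holds for all embedded spheres and for an open and dense set of closed embedded surfaces.

We approximate by graphs in $\R^4$, as in \cite{ES}. Let $G(x,t)$ be smooth, with bounded derivatives and $|G|\le\eps\le1$. Let $\Phi^0$ be a smooth monotone truncation of the signed distance to $\Gamma_0$, equal to it near $\Gamma_0$. For $0\le s_j\le\sqrt j$ solve
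\begin{equation}\label{graph}
 \Phi_t=\sqrt{1+|\nabla\Phi|^2}\,\Big(\nabla\cdot\frac{\nabla\Phi}{\sqrt{1+|\nabla\Phi|^2}}-G\Big),\qquad\Phi(\cdot,0)=j\Phi^0-s_j .
\end{equation}
By the maximum principle the gradient grows at most exponentially, so the solution is smooth for all time. Its graph moves by $V=-H+G$, with $\nu$ pointing downwards. The initial graphs have uniformly bounded area ratios and converge locally smoothly to $\Gamma_0\times\R$.

Let $\mathfrak F_\eps$ consist of the families $\mu=(\mu_t)$ of Radon measures on $\R^3$ such that $\mu_t\times\mathcal L^1$ is, for almost every $t$, the limit of the area measures of a sequence of such graphs. Here $j\to\infty$, and $G$ may vary along the sequence. By a diagonal argument $\mathfrak F_\eps$ is sequentially compact. We use the following standard facts about smooth flows with $|V+H|\le\eps$ and their limits.

(F1) Huisken's computation shows that $e^{\eps^2s^2/4}\Theta(X,s)$ is nondecreasing in $s$, where $\Theta(X,s)$ is the Gaussian area ratio at scale $s$. So the density $\Theta(X)$ exists and is jointly upper semicontinuous in the point and the flow. Supports converge locally in Hausdorff distance. Area and $\iint H^2$ are locally bounded.

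(F2) If such flows converge and the limit has density one at $X$, then near $X$ they are eventually single graphs, bounded in $W^{2,1}_q$ for every $q<\infty$. This is White's regularity theorem \cite{Wh05} with a bounded force. Indeed, if the $C^{1,1/2}$ regularity scale degenerated, rescaling at a nearly worst point and using the $W_q^{2,1}$ estimates would produce a nonflat smooth mean curvature flow with all Gaussian ratios equal to one, which is impossible. The statement includes $t=0$: extend the flows as stationary to negative times and localize (F1).

(F3) If the bound on the force tends to zero along the sequence, as it does under blow-up, then a subsequence converges to a unit-regular, cyclic, integral Brakke flow \cite{Ilm,Wh05,Wh09}.

\begin{lemma}\label{structure}
Let $\Gamma_0$ be generic. There is $\eps_0>0$ such that the supports $\M$ of all $\mu\in\mathfrak F_{\eps_0}$ lie in a fixed compact set and have the geometric properties in Definition~\ref{adm}, with smoothness and smooth convergence replaced by local bounds in $W^{2,1}_q$.
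\end{lemma}

\begin{proof}
The supports inherit from the graphs the avoidance of barriers with $V+H<-\eps$. For small $\eps$, comparison with shrinking spheres confines them to a fixed compact set.

We claim that all densities are less than $\Upsilon$ if $\eps$ is small. Otherwise (F1) and (F3) give a Brakke flow $\mu$ starting from $\Gamma_0$ that has a point of density at least $\Upsilon$. Let $t_0>0$ be the first time of such a point. Before $t_0$ all densities are less than $2$, so $\mu_t$ has multiplicity one for almost every $t<t_0$. Its support lies in the level set flow \cite{Ilm}, whence $\mu_t\le\mu_t^0$ for these $t$. The densities at time $t_0$ are therefore at most $\sqrt{2\pi/e}$, a contradiction.

Let $\mu\in\mathfrak F_{\eps_0}$. By (F1), a limit of blow-ups about points $X_j\to X$ has entropy at most $\Theta(X)<\Upsilon$. Theorem~\ref{chh}, (F2) and (F3) now give (ii). They also show that the regular points are those of density one.

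Off $\M\times\R$, each compact connected set eventually lies above or below the approximating graphs, after passing to a subsequence. This defines $\Omega^-$ and $\Omega^+$. They lie on opposite sides of $\Reg$ by (F2), and $\Omega^-$ is bounded because $\M$ is compact.
\end{proof}

\subsection{The construction}

\begin{lemma}\label{prescribed}
If $g=G(x,t)$ and $f=F(x,t)$ do not depend on $u$ and $|G|\le\eps_0$, then there is an admissible solution whose track is the support of an element of $\mathfrak F_{\eps_0}$. It satisfies $|u|\le\sup|u^0|+t\sup|F|$.
\end{lemma}

\begin{proof}
The integral of $|\nu_4|$ over the part of a graph above a ball is the volume of that ball. Over $|x|\le j^{1/20}$ and $t\le j^{1/20}$, its space--time integral is thus at most $Cj^{1/5}$. For the solution of \eqref{graph} with $s_j=0$, divide the heights $[0,\sqrt j]$ into intervals of length about $j^{1/4}$. One of them carries at most $Cj^{-1/20}$ of this integral. Take its midpoint as $s_j$.

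With this choice $\nu_4\to0$ locally in $L^2$. For a test function $\zeta$,
\[
 \iint\partial_4\zeta=\iint(\nu\cdot\nabla\zeta+H\zeta)\,\nu_4\longrightarrow0 .
\]
So a subsequential limit is invariant under translation in $x_4$ and defines an element of $\mathfrak F_{\eps_0}$.

By (F2) it solves $V=-H+G$ on $\Reg$. Schauder estimates upgrade the conclusions of Lemma~\ref{structure} to smoothness and smooth convergence. We thus have an admissible solution with $u=f=0$, to which Lemma~\ref{weighted} applies. Part (b) provides the solution of $L_0u=F$ with initial values $u^0$, and part (a) gives its bound.
\end{proof}

\begin{theorem}\label{exist}
For every generic $\Gamma_0$ there is $\eps_0>0$ with the following property. For all $u^0$, $f$ and $g$ as in \eqref{model} with $\sup|g|\le\eps_0$, the problem has a unique admissible solution. It becomes extinct in finite time, and Theorem~\ref{main} applies throughout its evolution.
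\end{theorem}

\begin{proof}
We first introduce a delay in the coupling. For $\delta>0$ take a smooth partition of unity $\zeta_{iy}$ on $\R^3\times[0,\infty)$, indexed by integers $i\ge0$ and $y\in\delta\mathbb Z^3$. Let $\zeta_{iy}$ be supported in $B(y,2\delta)\times((i-1)\delta^2,(i+1)\delta^2)$. For $\bar u=\sum c_{iy}\zeta_{iy}$, consider the solution in Lemma~\ref{prescribed} with $G=g(x,t,\bar u)$ and $F=f(x,t,\bar u)$.

We require $c_{iy}$ to be the value of $u$ at some regular point of $B(y,3\delta)\times\{(i-2)_+\delta^2\}$, or zero if there is none. By Corollary~\ref{unique}, changing $c_{iy}$ does not affect the solution for $t<(i-1)\delta^2$. So the requirement can be met recursively in $i$, and only finitely many coefficients are nonzero. Call the result $(\M_\delta,u_\delta)$. The functions $u_\delta$ are uniformly bounded.

Let $\delta\to0$ along a sequence for which the flows converge in $\mathfrak F_{\eps_0}$. Let $\M$ be the support of the limit. Near a regular point of $\M$, the surfaces are graphs $x_3=v_\delta(x',t)$, bounded in $W^{2,1}_q$. In these coordinates, with $\nu$ pointing upwards,
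\begin{equation}\label{local}
 v_t=a^{ij}v_{ij}+G\sqrt{1+|\nabla v|^2},\qquad
 u_t=a^{ij}u_{ij}+G\frac{\nabla v\cdot\nabla u}{\sqrt{1+|\nabla v|^2}}+F,
\end{equation}
where $a^{ij}=\delta_{ij}-v_iv_j/(1+|\nabla v|^2)$. The leading coefficients are uniformly H\"older continuous and the others are bounded. Hence the $u_\delta$ are locally bounded in $W_q^{2,1}$. A subsequence converges locally uniformly, with its spatial gradient, to a bounded function $u$ on $\Reg$.

In such a chart the surface moves by $o(\delta)$ during a time $3\delta^2$. So the sampling points exist, and $\bar u-u_\delta\to0$ locally uniformly on the surface. The limit therefore solves \eqref{local} with $G=g(x,t,u)$ and $F=f(x,t,u)$.

Alternating Schauder estimates in the two equations bound all derivatives of $v$ and $u$, up to the initial time. The bounds depend only on the data, on $\sup|u|$ and on the local $W_q^{2,1}$ norm of $v$, so they are uniform under blow-up. With Lemma~\ref{structure}, this shows that $(\M,u)$ is admissible and that $\M$ is compact. Uniqueness is Corollary~\ref{unique}.
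\end{proof}

\end{document}
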